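# Rational maps with large derivatives: backward contraction, invariant measures, and approximation by hyperbolic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a rational map whose derivative tends to infinity, at no prescribed rate, along the orbit of each critical value in the Julia set. We prove that $f$ is backward contracting, has no irrationally indifferent cycles or Herman rings, and is a limit of hyperbolic maps. If $f$ has no parabolic cycles, it follows that $f$ has a super-polynomially mixing invariant measure that is absolutely continuous with respect to its conformal measure. We also answer Rivera-Letelier's question on Cremer points, and prove a connecting lemma in the case he left open, where the Julia set is the whole sphere.

## 1. Introduction

Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$, and let $\mathrm{Crit}'$ be the set of its critical points in $J$. Distances and derivatives are spherical, and the sphere has diameter $\pi$. We study the *large derivatives* condition
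$$
\lim_{n\to\infty}|Df^n(f(c))|=\infty\qquad\text{for every }c\in\mathrm{Crit}'. \tag{LD}
$$

### Previous results

For interval maps, Bruin, Rivera-Letelier, Shen and van Strien [BRSS] proved that (LD) gives backward contraction and an absolutely continuous invariant measure. Their proof uses the one-sided Koebe principle, which has no complex analogue. For complex maps, the best results I know are the following.

* Rivera-Letelier [RL] proved backward contraction under the summability condition $\sum_n|Df^n(f(c))|^{-1}<\infty$. For backward contracting maps **with $J\ne\widehat{\mathbb C}$**, he proved a connecting lemma and deduced expansion away from critical points. He asked for a direct proof of this expansion, and whether a backward contracting map can have a Cremer point [RL, §1.5].
* Li and Shen [LS] proved that (LD) implies backward contraction for **polynomials that are at most finitely renormalizable and have only hyperbolic cycles**. Their proof uses puzzles and complex bounds.
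* In these two cases (summable maps without parabolic cycles, and the Li–Shen polynomials), Rivera-Letelier and Shen [RS] constructed super-polynomially mixing measures, improving on Graczyk and Smirnov [GS]. Recent work still relies on the same two cases [X1, X2].
* Summability implies structural instability, by work of Avila, Levin and Makienko (see the references in [RL]). When $J=\widehat{\mathbb C}$, approximation by hyperbolic maps was known for Misiurewicz maps [BE, BG, G] and for Collet–Eckmann maps satisfying additional conditions [AGMV].

### New results

**Main Theorem.** *Let $f$ be any rational map of degree at least two satisfying (LD).*

1. *The map $f$ is backward contracting and has no Cremer points, Siegel discs or Herman rings. Every compact forward invariant subset of $J$ without critical or parabolic periodic points is hyperbolic.*
2. *The map $f$ is a limit of hyperbolic maps of degree $d$. If $J=\widehat{\mathbb C}$, it is also a limit of strictly postcritically finite maps, and it lies in the support of the bifurcation measure.*
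3. *Suppose $f$ has no parabolic cycles. Then $J$ carries a unique conformal measure of exponent $\dim_H J$. There is a unique invariant probability absolutely continuous with respect to it, and this probability is super-polynomially mixing. Either $J=\widehat{\mathbb C}$ or $\dim_HJ<2$. If $J$ is connected, it is locally connected.*

To my knowledge, part 2 is new even for general Collet–Eckmann maps with $J=\widehat{\mathbb C}$.

The Main Theorem follows from three results that need only a large constant. For $c\in\mathrm{Crit}'$, let $\widetilde B(c,\delta)$ be the component of $f^{-1}(B(f(c),\delta))$ containing $c$. Put $\widetilde B(\delta)=\bigcup_{c\in \mathrm{Crit}'}\widetilde B(c,\delta)$.

* $f$ satisfies **LD($K$)** if there is a neighbourhood $\Omega$ of $\mathrm{Crit}'$ such that $|Df^n(f(c))|\ge K$ whenever $c\in\mathrm{Crit}'$, $n\ge1$ and $f^n(c)\in\Omega$.
* $f$ satisfies **BC($r$)** if, for all small $\delta$, all $c\in\mathrm{Crit}'$, all $n\ge0$ and every component $W$ of $f^{-n}(\widetilde B(c,r\delta))$,
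$$\operatorname{dist}(W,f(\mathrm{Crit}'))\le\delta\ \Longrightarrow\ \operatorname{diam}W<\delta .$$

The map is *backward contracting* if BC($r$) holds for all $r$. Including the Fatou critical values in this definition changes nothing, because orbits starting near them stay away from $\mathrm{Crit}'$. As in [LS, RS], both conditions exclude a point of $\mathrm{Crit}'$ being mapped to a critical point by a positive iterate. Condition (LD) implies LD($K$) for every $K$.

As in [RL, §2.3], we use a Möbius coordinate in which $\operatorname{diam}J>\pi/2$. This matters only for the numerical constants.

**Theorem A.** *There is $C(d)$ such that LD($C(d)r$) implies BC($r$), for every rational map of degree $d$ and every $r>1$.*

**Theorem B.** *There is an absolute constant $A$ with the following property. A rational map satisfying BC($A$) has no Cremer points, Siegel discs or Herman rings. Every compact forward invariant subset of its Julia set without critical or parabolic periodic points is hyperbolic.*

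**Theorem C (connecting lemma).** *For each $d$ there are $r,L>1$ with the following property. Let $f$ have degree $d$, satisfy BC($r$) and $J=\widehat{\mathbb C}$, and not be a flexible Lattès map. Let $c_1,\dots,c_q$ be its distinct critical points and put $v_i=f(c_i)$. Given a neighbourhood $\mathcal N$ of $f$, the following hold for all small $\delta$.*

1. *There are preperiodic points $w_i\in B(v_i,\delta)$ whose orbits avoid $\widetilde B(L\delta)$.*
2. *Let $w_i\in B(v_i,\delta)$ be any points whose orbits avoid $\widetilde B(L\delta)$, and let $E$ be the closure of the union of these orbits. Then there are $g\in\mathcal N$, with critical points $c_i(g)$ of the same local degrees as the $c_i$, and an embedding $h:E\to\widehat{\mathbb C}\setminus\mathrm{Crit}(g)$, such that*
$$g\circ h=h\circ f,\qquad g(c_i(g))=h(w_i)\quad(1\le i\le q).$$

Theorems A and B rest on one new device. When the pull-back of a disc meets a critical point, we recentre the disc on the orbit of that critical point and use induction on time. Recentring loses a constant factor. A second use of the induction hypothesis, on the remaining part of the orbit, recovers it. This replaces Przytycki's shrinking neighbourhoods, which require summability.

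The connecting lemma of [RL] needs a set of positive area that avoids the critical points, and there is none when $J=\widehat{\mathbb C}$. For Theorem C we prove transversality by an invariant cone argument instead.

## 2. The recentring lemma

Let $D$ be a connected open set containing $f^n(x)$, and let $0\le k\le n$. The *$k$-th pull-back of $D$ along $x$* is the component of $f^{-k}(D)$ containing $f^{n-k}(x)$. It is *univalent* if $f^k$ is injective on it. We use three standard facts.

**Fatou critical orbits.** Let $\mathcal P$ be the closure of the forward orbits of the Fatou critical points. Then $\mathcal P\cap J$ consists of parabolic periodic points. In particular $\mathcal P\cap\mathrm{Crit}'=\emptyset$.

**Koebe** [RL, §2.3]. There is a small $\rho_0=\rho_0(f)$ such that every univalent inverse branch $\varphi$ of an iterate on $B(p,s)$, with $s\le\rho_0$, has distortion on $B(p,ts)$ bounded in terms of $t<1$ alone. Thus the image of a disc $B(y,s')\subset B(p,ts)$ has inner and outer radius about $\varphi(y)$ comparable to $s'|D\varphi(p)|$.

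**Shrinking.** Fix $t<1$. Suppose that $\varphi$ is such a branch of $f^{-n}$ and that $B(p,ts)$ meets $J$. Then $\varphi(B(p,ts))$ is uniformly small when $s$ is small or $n$ is large. Otherwise, by Koebe, $\varphi(B(p,s))$ would contain a disc of definite radius centred on $J$. But the iterates of such discs have diameters bounded below, and contain $J$ after a bounded time.

**Lemma 1.** *There is an absolute constant $A\ge4$ with the following property. Let $p=f^n(x)$, $2s\le\rho_0$ and $B(p,2s)\cap\mathcal P=\emptyset$. Suppose that some pull-back of $B(p,2s)$ along $x$ is not univalent, and let $m\in[1,n]$ be the first such index.*

*Then there is $c\in\mathrm{Crit}'$ with $p':=f^m(c)\in B(p,2s)$ such that the following holds for $1\le k\le m$, $c'\in\mathrm{Crit}'$ and small $\eta$. If the $k$-th pull-back of $B(p',s/2)$ along $c$ lies in $\widetilde B(c',\eta)$, then the $k$-th pull-back of $B(p,s)$ along $x$ lies in $\widetilde B(c',A\eta)$.*

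*Proof.* For $j<m$, let $\varphi_j$ be the branch of $f^{-j}$ on $B(p,2s)$ with $\varphi_j(p)=f^{n-j}(x)$.

If $f^{n-m}(x)$ is critical, call it $c$, and put $p'=p$ and $\varphi_m(p)=c$. Otherwise take the largest disc centred at $p$ on which the branch $\varphi_m$ exists. Its radius is less than $2s$, and $\varphi_m$ fails to continue across some boundary point $p'$. Since $\varphi_{m-1}$ is holomorphic near $p'$, the branch $\varphi_m$ tends to a critical point $c$ along the segment $[p,p']$.

In both cases $f^m(c)=p'\notin\mathcal P$, so $c\in\mathrm{Crit}'$. Moreover, for $k\le m$, the map $\varphi_k$ is continuous on $[p,p']$ and $\varphi_k(p')=f^{m-k}(c)$.

Put $D=B(p,15s/8)$ and $D'=B(p',s/2)$. Let $D_j$ and $D'_j$ be their pull-backs along $x$ and $c$ respectively. Choose $y\in[p,p']$ within $7s/4$ of $p$ and within $s/4$ of $p'$. Then $B(y,s/8)\subset D\cap D'$. Lifting the segments $[p,y]$ and $[y,p']$ shows that $\varphi_k(y)\in D_k\cap D_k'$.

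Suppose $D'_k\subset\widetilde B(c',\eta)$. Then
$$\varphi_{k-1}(B(y,s/8))\subset D'_{k-1}\subset B(f(c'),\eta).$$
The branch $\varphi_{k-1}$ is univalent on $B(p,2s)$. Hence Koebe gives $D_{k-1}\subset B(f(c'),A\eta)$, with $A$ absolute. The set $D_k$ is connected, maps into this disc, and meets $\widetilde B(c',\eta)$. So $D_k\subset\widetilde B(c',A\eta)$. ∎

## 3. Proof of Theorem A

Constants in this section depend only on $d$. Assume LD($K$). Choose $\varepsilon$ so small that $\widetilde B(\varepsilon)$ lies in $\Omega$, misses $\mathcal P$, and has one component for each point of $\mathrm{Crit}'$, of diameter less than $\rho_0$.

We also require that, on $\widetilde B(c,\varepsilon)$, the quantities $\operatorname{dist}(f(z),f(c))$ and $|Df(z)|$ are within a factor $2$ of $a_c\operatorname{dist}(z,c)^{\ell_c}$ and $\ell_ca_c\operatorname{dist}(z,c)^{\ell_c-1}$ respectively. Here $\ell_c$ is the local degree and $a_c>0$.

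Call $B(p,s)$ *admissible* if $B(p,4s)\subset\widetilde B(c,\varepsilon)$ for some $c$. For such a disc put
$$\sigma(p,s)=a_c\,s\,(s+\operatorname{dist}(p,c))^{\ell_c-1},$$
which is comparable to the diameter of its image. The local estimates give $C_0\ge1$ with the following properties.

* **(a)** For admissible discs, $s|Df(p)|\le C_0\sigma(p,s)$ and $\sigma(p,s)\le C_0\varepsilon$.
* **(b)** If $B(p,s)$ is admissible and $p'\in B(p,2s)$, then $B(p',s/2)$ is admissible and $\sigma(p',s/2)\le C_0\sigma(p,s)$.
* **(c)** If $\delta\le\varepsilon/C_0$ and $z\in\widetilde B(c,\delta)$, there is an admissible disc $B(z,s')\supset\widetilde B(c,\delta)$ with $\sigma(z,s')\le C_0\delta$.

**Lemma 2.** *There is $C_1$ such that the following holds when $K$ is large, with $\kappa=C_1/K$. Let $c\in\mathrm{Crit}'$, $n\ge1$ and $p=f^n(c)$, and let $B(p,s)$ be admissible. Then for some $k\in[1,n]$, the $k$-th pull-back of $B(p,s)$ along $c$ lies in $\widetilde B(\kappa\sigma(p,s))$.*

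*Proof.* We use strong induction on $n$, simultaneously for all $c$ and $s$. Write $\sigma=\sigma(p,s)$. The $n$-th pull-back of $B(p,2s)$ contains $c$. So there is a first index $m\le n$ at which the pull-back is not univalent.

*Case $m=n$.* This includes $n=1$. The branch $\varphi$ of $f^{-(n-1)}$ sending $p$ to $f(c)$ is univalent on $B(p,2s)$, and
$$|D\varphi(p)|=\frac{|Df(p)|}{|Df^n(f(c))|}\le\frac{|Df(p)|}{K}.$$
By Koebe and (a), $\varphi(B(p,s))\subset B(f(c),C_1\sigma/K)$ for a constant $C_1$. This defines $C_1$, and $k=n$ works.

*Case $m<n$.* Take $K$ so large that $AC_0^3\kappa\le1$. Let $p'$ be given by Lemma 1. By (b), the induction hypothesis at time $m$ applies to $B(p',s/2)$. Lemma 1 then gives $k\in[1,m]$ and $c'$ such that the $k$-th pull-back $W$ of $B(p,s)$ along $c$ satisfies
$$W\subset\widetilde B(c',AC_0\kappa\sigma).$$

By (a), $AC_0\kappa\sigma\le\varepsilon/C_0$. Apply (c) at $z=f^{n-k}(c)\in W$. It gives an admissible disc $B(z,s')\supset W$ with
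$$\sigma(z,s')\le AC_0^2\kappa\sigma\le\sigma.$$
Since $1\le n-k<n$, the induction hypothesis applies a second time. Some pull-back of $B(z,s')$ along $c$ lies in $\widetilde B(\kappa\sigma)$, and it contains the corresponding pull-back of $B(p,s)$. ∎

Lemmas 1 and 2, together with (b), give the following alternative for an arbitrary point $x$.

> **(∗)** Let $p=f^n(x)$ and let $B(p,s)$ be admissible. Either the $n$-th pull-back of $B(p,2s)$ along $x$ is univalent, or for some $k\in[1,n]$ the $k$-th pull-back of $B(p,s)$ lies in $\widetilde B(AC_0\kappa\sigma(p,s))$.

Fix $r>1$ and let $\delta$ be small. We prove the following claim by induction on $n\ge1$.

*If $x\in\widetilde B(c_0,2\delta)$ and $p=f^n(x)\in\widetilde B(c,r\delta)$, then the $(n-1)$-th pull-back $W$ of $\widetilde B(c,r\delta)$ along $x$ has diameter less than $\delta$.*

The claim implies BC($r$), since a set within distance $\delta$ of $f(c_0)$ contains $f(x)$ for some $x\in\widetilde B(c_0,2\delta)$.

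By (c), choose $B(p,s)\supset\widetilde B(c,r\delta)$ with $\sigma(p,s)\le C_0r\delta$. Let $M$ be a large constant. For small $\delta$ the disc $B(p,Ms)$ is admissible, and $\sigma(p,Ms)\le M^dC_0r\delta$. Apply (∗) to it.

In the first alternative, let $\varphi$ be the branch of $f^{-(n-1)}$ on $B(p,2Ms)$ with $\varphi(p)=f(x)$. Its image does not contain $B(f(c_0),2\delta)$, for otherwise the $n$-th pull-back would contain $c_0$. So the image does not contain $B(f(x),4\delta)$. Koebe gives $Ms|D\varphi(p)|\le C\delta$, and then $\operatorname{diam}W\le C'\delta/M$. Fix $M>C'$.

In the second alternative, suppose $K\ge C(d)r$ with $C(d)$ large. Then for some $k\in[1,n]$, the $k$-th pull-back of $\widetilde B(c,r\delta)$ lies in some $\widetilde B(c',\delta/3)$. If $k=n$, then $W\subset B(f(c'),\delta/3)$. If $k<n$, apply the induction hypothesis at time $n-k$ to $\widetilde B(c',r\delta)$. This proves the claim and Theorem A. ∎

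## 4. Proof of Theorem B

Assume BC($A$), with $A$ from Lemma 1.

**Lemma 3.** *For each small $\eta$ there is $s_0>0$ with the following property. Suppose that $s\le s_0$, that $B(f^n(x),4s)\cap\mathcal P=\emptyset$, and that $x,\dots,f^{n-1}(x)\notin\widetilde B(A\eta)$. Then the $n$-th pull-back of $B(f^n(x),2s)$ along $x$ is univalent.*

*Proof.* By Shrinking, choose $s_0\le\rho_0/2$ so that $\operatorname{diam}\varphi(B(p,s))<\eta$ whenever $p\in J$, $s\le s_0$ and $\varphi$ is a univalent inverse branch on $B(p,2s)$. Call $B(p,s)$ *allowed* if $s\le s_0$ and $B(p,4s)\cap\mathcal P=\emptyset$. In that case $B(p',s/2)$ is allowed for every $p'\in B(p,2s)$.

We claim that for $c\in\mathrm{Crit}'$ and $n\ge1$, the $n$-th pull-back along $c$ of an allowed disc $B(f^n(c),s)$ lies in $\widetilde B(c,\eta)$.

Use induction on $n$, and let $m$ be as in Lemma 1. If $m=n$, the claim follows from the choice of $s_0$. If $m<n$, the induction hypothesis and Lemma 1 place the $m$-th pull-back in some $\widetilde B(c',A\eta)$. The $(n-1)$-th pull-back contains $f(c)$, so it has diameter less than $\eta$ by BC($A$). This proves the claim.

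If the pull-back in the lemma were not univalent, the claim and Lemma 1 would give $f^{n-m}(x)\in\widetilde B(A\eta)$ for some $m\in[1,n]$. This contradicts the hypothesis. ∎

Let $E\subset J$ be compact and forward invariant, with no critical or parabolic periodic points. For fixed small $\eta$ and $s$, Lemma 3 applies to every $x\in E$ and every $n$. By Shrinking and Koebe, $|Df^n|\to\infty$ uniformly on $E$. Thus $E$ is hyperbolic. In particular there are no Cremer cycles.

Now let $\mathcal R$ be a cycle of rotation domains. Suppose first that some $c\in\mathrm{Crit}'$ lies in $\partial\mathcal R$. The invariant circles near $\partial\mathcal R$ have diameters bounded below. So for small $\delta$, one of them contains an arc $\gamma$ joining $\widetilde B(c,\delta)$ to $\partial\widetilde B(c,3\delta)$ within the closure of $\widetilde B(c,3\delta)$.

Some iterate $f^n$, with $n\ge1$, is so close to the identity on $\gamma$ that $f^n(\gamma)\subset\widetilde B(c,4\delta)$. But $f(\gamma)$ comes within $\delta$ of $f(c)$ and has diameter at least $2\delta$. This contradicts BC(4).

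Hence $\mathcal R$ avoids $\widetilde B(A\eta)$ for small $\eta$. Near a non-parabolic point of $\partial\mathcal R$, choose an allowed disc $B(p,s)$ that meets $J$ and has $p\in\mathcal R$. By Lemma 3, the branches of $f^{-n}$ along the backward orbit of $p$ in $\mathcal R$ are univalent on $B(p,2s)$. Their derivatives at $p$ are bounded below, because the dynamics on $\mathcal R$ is a rotation. This contradicts Shrinking. ∎

## 5. Proof of Theorem C

Let $f$ be as in Theorem C. We fix a small $\tau=\tau(d)<1/100$. Except in Lemma 5, the letter $C$ denotes constants that depend only on $d$ and are independent of $\tau$. Put $L=2\tau^{-5}$ and take $r\ge\max(A,4\tau^{-7})$.

By Theorem B, $f$ has no neutral cycles and is expanding away from its critical points. A point $x$ is *conical* if, for some $a>0$ and infinitely many $n$, the $n$-th pull-back of $B(f^n(x),a)$ along $x$ is univalent. After increasing $r=r(d)$, we may use two published results.

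* **(R1)** Area is ergodic for $f$, and the non-conical points have Hausdorff dimension less than $1$ [RS, Main Theorem, Theorem B and §6].
* **(R2)** A rational map with an invariant line field on a positive-area set of conical points is a flexible Lattès map [LM, §8].

### 5.1. Parameter space and a nest of neighbourhoods

Choose three repelling periodic points that are not critical values, and rotate the sphere so that one of them is $\infty$. Let $\ell_i$ be the local degree at $c_i$.

Tangent vectors to $\mathrm{Rat}_d$ at $f$ are the holomorphic sections $u$ of $f^*T\widehat{\mathbb C}$, a line bundle of degree $2d$. Their jets of order $\ell_i-2$ at the $c_i$ can be prescribed freely, since $\sum(\ell_i-1)=2d-2$. By the implicit function theorem, the nearby maps having a critical point of local degree $\ell_i$ near each $c_i$ form a manifold of dimension
$$2d+1-\sum(\ell_i-2)=q+3.$$

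Requiring the three periodic points to stay in place gives a submanifold $\Lambda$ of dimension $q$, because Möbius conjugation moves these points independently. Identify $\Lambda$ with a neighbourhood of $0$ in $T=T_f\Lambda$, by a chart tangent to the identity. Write $f_\lambda$, $c_i(\lambda)$ and $v_i(\lambda)$ for the maps, critical points and critical values. For $u\in T$,
$$u(z)=u(c_i)+O((z-c_i)^{\ell_i-1}),\qquad Dv_i(0)u=u(c_i). \tag{1}$$

Fix a small $\delta_0$ and put $\delta_k=\tau^k\delta_0$. Given open sets $V_k=\bigcup_iV_k^i$, let $\mathcal K_k$ be the set of points whose orbits never enter $V_k$. Call the components of its complement *$k$-gaps*. The next construction follows [RL, §6].

**Lemma 4.** *There are open sets $V_k^i$ ($k\ge0$) and $U_k^i$ ($k\ge1$), with $U_k^i=U_k^j$ whenever $v_i=v_j$, such that:*

1. *$\widetilde B(c_i,\delta_k)\subset V_k^i\subset\widetilde B(c_i,2\delta_k)$ and $\partial V_k\subset\mathcal K_k$;*
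2. *$B(v_i,\delta_k)\subset U_k^i\subset B(v_i,2\delta_k)$ and $f(\partial V_k^i)\subset\partial U_k^i\subset\mathcal K_{k-1}$;*
3. *if $2\delta_k/r\le\delta\le\delta_0$, a $k$-gap within $\delta$ of a critical value has diameter less than $\delta$;*
4. *every $k$-gap has diameter at most $4^{-k}\pi$.*

*Proof.* Let $V_0^i$ be the component containing $c_i$ of the set of points whose orbits enter $\widetilde B(\delta_0)$. By [RL, Lemma 6.2], BC(2) gives $V_0^i\subset\widetilde B(c_i,2\delta_0)$. So part 1 holds for $k=0$.

Suppose part 1 holds for $k$. Since $\partial V_k\subset\mathcal K_k$, the first landing time in $V_k$ is constant on each $k$-gap. So each gap lies in a pull-back of some $\widetilde B(c_i,2\delta_k)$, and BC($r$) gives part 3.

Let $U_{k+1}^i$ be the union of $B(v_i,\delta_{k+1})$ and the $k$-gaps that meet it. Put $V_{k+1}^i=f^{-1}(U_{k+1}^i)\cap\widetilde B(c_i,3\delta_{k+1})$. Parts 1 and 2 for $k+1$ follow from part 3 and the definition.

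For part 4, let $G$ be a $(k+1)$-gap that first lands in $V_{k+1}^i$ at time $n$. Pull back $\widetilde B(c_i,\delta_k)$ along $G$. If a pull-back of positive index contained a critical point, BC($r$) would place it in $\widetilde B(\delta_{k+1})\subset V_{k+1}$, contradicting the choice of $n$. So the $n$-th pull-back is univalent. It lies in a $k$-gap $G'$. By Koebe,
$$\operatorname{diam}G\le C\tau^{1/d}\operatorname{diam}G'\le\tfrac14\operatorname{diam}G'.\qquad ∎$$

The sets $\mathcal K_k$ increase with $k$. They are hyperbolic by Theorem B, and nowhere dense because $J=\widehat{\mathbb C}$. For small $\delta_0$ they contain the three marked periodic points. By Lemma 4(3),
$$\text{either } v_i\in\mathcal K_k,\text{ or the $k$-gap containing $v_i$ has diameter less than }\delta_{k+4}. \tag{2}$$

A hyperbolic set has an equivariant holomorphic motion over some neighbourhood of $f$ [Sh]. We need to control the size of this neighbourhood for $\mathcal K_k$ as $k\to\infty$.

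### 5.2. Infinitesimal rigidity

**Lemma 5.** *Let $u\in T$. Suppose a continuous vector field $X$ on the sphere vanishes at the three marked points and satisfies $u=X\circ f-Df\cdot X$. Then $u=0$.*

*Proof.* Constants here may depend on $f$ and $X$. We first show that $\bar\partial X\in L^\infty$.

Let $R(x)$ be the supremum of the radii $a\le\rho_0$ that witness that $x$ is conical, and put $R(x)=0$ if there are none. Shrinking gives $R(f(x))=R(x)$ for noncritical $x$. By (R1), $R$ equals a constant $R_*>0$ almost everywhere, and $\{R=0\}$ has zero length.

On a univalent pull-back by $f^n$, iterating the equation shows that $X-(Df^n)^{-1}X\circ f^n$ is holomorphic. Suppose $R(x)>a$. By Koebe and Shrinking, there are then arbitrarily small $s$, and holomorphic fields $H$, with
$$\sup_{B(x,10s)}|X-H|\le Cs/a. \tag{3}$$

Work in a coordinate disc. Let $\psi$ be a test function supported in an open set $O$, and let $\epsilon>0$. We claim that $\operatorname{supp}\psi$ has a finite cover by discs $B(x_j,s_j)$ with $s_j<\epsilon$, and that there are holomorphic $H_j$, such that
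$$\sum_js_j\sup_{B(x_j,10s_j)}|X-H_j|\le C\operatorname{area}(O)+\epsilon. \tag{4}$$
We cover three kinds of points separately.

* For points with $R=R_*$, the $5r$-covering lemma gives discs in $O$ that satisfy (3) with $a=R_*/2$ and have $\sum s_j^2\le C\operatorname{area}(O)$.
* For each integer $b\ge1$, the set $\{R>1/b,\ R\ne R_*\}$ has zero area. Use the same argument, with $a=1/b$, inside an open set of such small area that the contribution to (4) is below $2^{-b-1}\epsilon$.
* Cover $\{R=0\}$ by discs whose radii have arbitrarily small sum, and take $H_j=0$.

A finite subcover satisfies (4).

The Harvey–Polking lemma [HP, Lemma 3.1], applied to dyadic squares covering these discs, gives smooth functions $\chi_j$ supported in $B(x_j,10s_j)$. They satisfy $|\chi_j|\le C$ and $|\nabla\chi_j|\le C/s_j$, and $\sum\chi_j=1$ on $\operatorname{supp}\psi$. Hence
$$\Big|\int X\,\bar\partial\psi\Big|=\Big|\sum_j\int(X-H_j)\,\bar\partial(\chi_j\psi)\Big|\le C(\operatorname{area}(O)+\epsilon)(\|\psi\|_\infty+\epsilon\|\nabla\psi\|_\infty).$$
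Letting $\epsilon\to0$ shows that $\bar\partial X$ is a measure bounded by a multiple of area.

So $\bar\partial X$ is a bounded Beltrami differential. It is $f$-invariant because $u$ is holomorphic, and therefore vanishes by (R2). Thus $X$ is a holomorphic vector field with three zeros. Hence $X=0$ and $u=0$. ∎

### 5.3. Transversality

A vector field is *quasiconformal* (qc) if it is continuous and its distributional $\bar\partial$-derivative is bounded. The use of such fields to detect horizontal directions follows the approach of Avila, Lyubich and de Melo [ALM]. We need two standard facts.

**(Q1)** Qc fields have modulus of continuity $O(t\log(1/t))$. Those vanishing at three given points, with a given bound on $\bar\partial X$, form a compact set in the uniform topology. If the field $X$ vanishes at $\infty$ and $|\zeta|\le1/2$, then in the plane coordinate
$$|X((1-\zeta)w+\zeta w')-(1-\zeta)X(w)-\zeta X(w')|\le C\|\bar\partial X\|_\infty|w'-w|\,|\zeta|^{1/2}.$$
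These follow from the integral formula for normalized solutions of the $\bar\partial$-equation [Ah, Ch. V].

**(Q2)** Two qc fields that agree on the boundary of an open set can be glued along it, and $\bar\partial$ of the result equals that of the respective pieces almost everywhere. Indeed, qc fields are locally in $W^{1,2}$, and a continuous $W^{1,2}$ function $Y$ vanishing on $\partial G$ satisfies $\nabla(1_GY)=1_G\nabla Y$. If also $\operatorname{diam}G\le\pi/4$, the Cauchy formula gives $|Y|\le C\|\bar\partial Y\|_\infty\operatorname{diam}G$ on $G$.

For $u\in T$ define, away from the critical points,
$$f^\#X=(Df)^{-1}(X\circ f-u).$$
This operation does not increase $\|\bar\partial X\|_\infty$.

We construct qc fields $X_k=X_k(u)$, linear in $u$, with $f^\#X_k=X_k$ on $\mathcal K_k$. Put
$$N_k=\|\bar\partial X_k\|_\infty,\qquad e_k^i=u(c_i)-X_k(v_i),\qquad t_k=\frac{|e_k|}{\delta_{k+1}},$$
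where $|e_k|$ is the largest spherical norm of the vectors $e_k^i$. Thus $t_k$ measures the speed of the critical values relative to $\mathcal K_k$.

To define $X_0$, restrict the holomorphic motion of $\mathcal K_0$ to a disc in direction $u$. Extend it to the sphere by Słodkowski's theorem and differentiate at $0$. Do this for a basis of $T$ and extend linearly. The field $X_0$ vanishes at the marked points.

**Lemma 6.** *The fields can be chosen so that $X_{k+1}=X_k$ on $\mathcal K_k$ and $f^\#X_{k+1}=X_{k+1}$ outside $V_{k+1}$. Moreover, for an absolute constant $C_*$,*
$$N_{k+1}\le N_k+C_*t_k, \tag{5}$$
$$|e_{k+1}-e_k|\le C\tau^3\delta_{k+1}(N_k+N_{k+1}), \tag{6}$$
$$\|X_{k+1}-X_k\|_\infty\le C4^{-k}(N_k+N_{k+1})\qquad(k\ge1). \tag{7}$$

*Proof.* Let $\beta_i$ be a smooth cut-off supported in $B(v_i,\delta_{k+1})$, equal to $1$ near $v_i$, with gradient at most $C/\delta_{k+1}$. Put
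$$Z_0=f^\#(X_k+\beta_ie_k^i)\ \text{ on }\widetilde B(c_i,\delta_{k+1}),\qquad Z_0=f^\#X_k\ \text{ elsewhere}.$$
Near $c_i$,
$$Z_0=\frac{X_k\circ f-X_k(v_i)}{f'}-\frac{u-u(c_i)}{f'}.$$
The first term tends to $0$ at $c_i$ by (Q1), and the second is holomorphic by (1). So $Z_0$ is qc on the sphere. It equals $X_k$ on $\mathcal K_k$, and $\|\bar\partial Z_0\|_\infty\le N_k+C_*t_k$.

Define $Z_{n+1}=Z_0$ on $V_{k+1}$ and $Z_{n+1}=f^\#Z_n$ elsewhere. By induction, $Z_n=X_k$ on $\mathcal K_k$. Since $f(\partial V_{k+1})\subset\mathcal K_k$, the two definitions agree on $\partial V_{k+1}$. By (Q2), every $Z_n$ is qc, with the same bound as $Z_0$.

On each $(k+1)$-gap the sequence $Z_n$ is eventually constant, and these gaps are dense. By compactness, $Z_n$ converges uniformly. Its limit $X_{k+1}$ is linear in $u$, has the stated invariance properties, and satisfies (5).

The difference $X_{k+1}-X_k$ vanishes on $\mathcal K_k$. So (Q2) gives (6) by (2), and gives (7) by Lemma 4(4). ∎

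**Lemma 7.** *There is $k_0\ge1$ such that, for all $k\ge k_0$, the function $t_k$ is a norm on $T$ and*
$$N_k\le C_*t_k,\qquad t_k\le2\tau\,t_{k+1}. \tag{8}$$

*Proof.* Consider the open cones $\mathcal C_k=\{u:N_k(u)<C_*t_k(u)\}$. For $u\in\mathcal C_k$, (5) gives $N_{k+1}<2C_*t_k$. Then (6) gives
$$|e_{k+1}-e_k|\le C\tau^3|e_k|\le|e_k|/2.$$
Hence $t_{k+1}\ge t_k/(2\tau)>2t_k$, and $u\in\mathcal C_{k+1}$. So the cones increase with $k$.

Suppose $u$ belongs to none of the cones. Then (5) gives $N_{k+1}\le2N_k$ for all $k$. By (7), $X_k$ converges uniformly to a continuous field $X$. The sets $V_k$ shrink to the critical points, so $u=X\circ f-Df\cdot X$. Lemma 5 gives $u=0$.

Thus the cones cover $T\setminus\{0\}$. By compactness of the unit sphere of $T$, some $\mathcal C_{k_0}$ equals $T\setminus\{0\}$. The lemma follows. ∎

### 5.4. Continuing the holomorphic motions

We use the following **separation principle**. Let a compact set $S$ move continuously by embeddings $h_t$, and let $a(t),b(t)$ be paths with $a(t),b(t)\notin h_t(S)$. Then whether $h_t(S)$ separates $a(t)$ from $b(t)$ does not depend on $t$.

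Indeed, this property is locally constant in $t$. That is clear near a time when $a=b$. Near other times it follows from Borsuk's criterion: $S$ separates $a$ from $b$ exactly when a Möbius map sending $a,b$ to $0,\infty$ is not null-homotopic as a map $S\to\mathbb C^*$.

For $k\ge k_0$, put $P_k(\rho)=\{\lambda\in T:t_k(\lambda)<\rho\}$. Call $(k,\rho)$ *good* if $P_k(\rho)\subset\Lambda$ and $\mathcal K_k$ has a holomorphic motion $h_\lambda$ over $P_k(\rho)$, based at $0$, such that for all $i$,
$$f_\lambda\circ h_\lambda=h_\lambda\circ f,\qquad c_i(\lambda)\notin h_\lambda(\mathcal K_k),\qquad v_i(\lambda)\notin h_\lambda(\mathcal K_k\setminus U_k^i). \tag{9}$$
By hyperbolicity and continuity, $(k_0,\rho)$ is good for small $\rho$.

Such a motion fixes the marked points. Its derivative at $0$ in direction $u$ is $X_k(u)|_{\mathcal K_k}$. This is because both are bounded solutions of $f^\#X=X$ on a hyperbolic set, and such a solution is unique.

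Suppose $(k,\rho)$ is good. Take any $w_i\in\mathcal K_k$ within $\delta_{k+4}$ of $v_i$; such points exist by (2). Choose $w_i'\in\partial U_k^i$ and define $\Psi=(\psi_1,\dots,\psi_q)$ by
$$\psi_i(\lambda)=\frac{v_i(\lambda)-h_\lambda(w_i)}{h_\lambda(w_i')-h_\lambda(w_i)}.$$
We use the maximum norm on $\mathbb C^q$.

**Lemma 8.** *We have*
$$|\Psi(0)|\le C\tau^4,\qquad C^{-1}\tau\,t_k(u)\le|D\Psi(0)u|\le C\tau\,t_k(u), \tag{10}$$
$$|\Psi(\lambda)-\Psi(0)-D\Psi(0)\lambda|\le C\,(t_k(\lambda)/\rho)^2\quad\text{on }P_k(\rho/20). \tag{11}$$
*If $\rho\le1$, then also*
$$v_i(\lambda)\notin h_\lambda(\mathcal K_k\setminus U_{k+1}^i)\quad\text{for }\lambda\in P_k(4\tau\rho). \tag{12}$$

*Proof.* The distance from $w_i$ to $w_i'$ is comparable to $\delta_k$. So $\zeta=\psi_i(0)$ satisfies $|\zeta|\le C\tau^4$. Differentiation gives
$$D\psi_i(0)u=\frac{e_k^i}{w_i'-w_i}+\frac{X_k(v_i)-(1-\zeta)X_k(w_i)-\zeta X_k(w_i')}{w_i'-w_i}.$$
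The largest of the first terms is comparable to $\tau t_k(u)$. By (Q1) and (8), the second terms are at most $C\tau^2t_k(u)$. This proves (10).

Schottky's theorem says that a holomorphic map $F:\mathbb D\to\mathbb C\setminus\{0,1\}$ satisfies
$$\log|F(z)|\le\frac{1+|z|}{1-|z|}\,\big(7+\log^+|F(0)|\big).$$
For $y\in\mathcal K_k\setminus\{w_i,w_i',\infty\}$, put
$$F_y(\lambda)=\frac{h_\lambda(y)-h_\lambda(w_i)}{h_\lambda(w_i')-h_\lambda(w_i)}.$$
Apply Schottky's theorem to $F_y$ and $1/F_y$ on complex lines through $0$. Since $11/9<5/4$, on $P_k(\rho/10)$ we obtain
$$|F_y|\le C\quad(y\in\partial U_k^i),\qquad|F_y|\ge\tau^{5/4}/C\quad(y\in\mathcal K_k\setminus U_{k+1}^i). \tag{13}$$
The cases $y=w_i'$ and $y=\infty$ are trivial.

By (9) and the separation principle, $h_\lambda(\partial U_k^i)$ separates $v_i(\lambda)$ from $\infty$. The first bound in (13) therefore gives $|\psi_i|\le C$ on $P_k(\rho/10)$. Cauchy estimates on complex lines give (11).

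Finally, if $\rho\le1$, then (10) and (11) give $|\Psi|\le C\tau^2$ on $P_k(4\tau\rho)$. For small $\tau$ this is below the second bound in (13). This proves (12). ∎

**Lemma 9.** *If $(k,\rho)$ is good and $\rho\le1$, then $(k+1,2\rho)$ is good.*

*Proof.* Let $P=P_{k+1}(2\rho)$. By (8), $P\subset P_k(4\tau\rho)$, so (12) holds on $P$. Put
$$S=\partial V_{k+1},\qquad E_0=\mathcal K_k\cup S,\qquad E_{n+1}=f^{-1}(E_n)\setminus V_{k+1}.$$
These sets increase and lie in $\mathcal K_{k+1}$. Their union contains the boundary of every $(k+1)$-gap, so it is dense in the nowhere dense set $\mathcal K_{k+1}$.

We extend the motion over $P$ to each $E_n$ in turn, keeping it away from the critical points, by solving
$$f_\lambda(h_\lambda(z))=h_\lambda(f(z)),\qquad h_0(z)=z.$$
Injectivity is automatic at each step. If two noncritical solutions meet, injectivity at the previous step shows that they solve the same equation. They then coincide, by uniqueness of lifts.

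By (12) and Lemma 4(2), $h_\lambda(f(S))$ contains no critical value of $f_\lambda$. Since $P$ is simply connected, the motion lifts to $S$ and avoids the critical points there. This treats $E_0$.

Let $z\in E_{n+1}\setminus E_n$. Then $z\notin\overline{V_{k+1}}$, so $S$ separates $z$ from every $c_i$. Continue the solution along a path in $P$ for as long as it is noncritical. By uniqueness of lifts it avoids $h_\lambda(S)$. It would also avoid $h_\lambda(S)$ at a first critical time, since $h_\lambda(S)$ contains no critical point. The separation principle now shows that there is no such time. So the solution continues along every path, and is holomorphic on $P$.

By the $\lambda$-lemma [MSS], the motion extends to $\mathcal K_{k+1}$, and it is equivariant by continuity. The separation principle applied to $S$ gives the second condition in (9) at level $k+1$. Applied to $\partial U_{k+1}^i$, together with (12), it gives the third. ∎

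Starting from $k_0$ and iterating Lemma 9, we find that $(k,1)$ is good for all large $k$. By (8), the sets $P_k(1)$ shrink to $\{0\}$.

### 5.5. Conclusion

Given small $\delta$, choose $k$ with $\delta_{k+5}<\delta\le\delta_{k+4}$. Then
$$2\delta_k<L\delta\le2\delta_{k-1}<\delta_{k-2}/2.$$

*Part 1.* We have $\delta/2\ge2\delta_{k-2}/r$. So Lemma 4(3) gives a point of $\mathcal K_{k-2}$ within $\delta/2$ of $v_i$. Its orbit contains two arbitrarily close points, and closing it up there gives an eventually periodic pseudo-orbit in a hyperbolic set. By shadowing, there is a preperiodic point $w_i\in B(v_i,\delta)$ whose orbit stays as close to $\mathcal K_{k-2}$ as we wish. In particular, this orbit can be made to avoid $\widetilde B(L\delta)$.

*Part 2.* The hypotheses give $E\subset\mathcal K_k$ and $\operatorname{dist}(w_i,v_i)<\delta_{k+4}$. Form $\Psi$ from these points $w_i$, with $\rho=1$. On the boundary of $P_k(\tau^2)$, Lemma 8 gives
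$$|\Psi(\lambda)-D\Psi(0)\lambda|\le C\tau^4<\tau^3/C\le|D\Psi(0)\lambda|.$$
By (10), $D\Psi(0)$ is injective. It is an isomorphism because $\dim T=q$. By Rouché's theorem in several variables, $\Psi$ has a zero $\lambda\in P_k(\tau^2)$.

Take $g=f_\lambda$ and $h=h_\lambda|_E$. For small $\delta$ we have $g\in\mathcal N$. This proves Theorem C. ∎

## 6. Proof of the Main Theorem

**Part 1** follows from Theorems A and B.

**Part 3.** If there are no parabolic cycles, part 1 shows that $f$ has no neutral cycles, is backward contracting, and is expanding away from critical points. These are exactly the hypotheses under which the assertions of part 3 are proved in [RS, Main Theorem and the corollaries in §2.2]. If $\mathrm{Crit}'$ is empty, $f$ is hyperbolic and the assertions are classical.

**Part 2, when $J=\widehat{\mathbb C}$.** A flexible Lattès map is itself strictly postcritically finite. In every other case, apply Theorem C with preperiodic $w_i$. The resulting maps $g$ converge to $f$. Their postcritical sets are finite and contain no critical point, so they are strictly postcritically finite.

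Every strictly postcritically finite map lies in the support of the bifurcation measure. This is proved in [BE], and in [BG] for flexible Lattès maps. The support is closed, so it contains $f$. Every map in the support is a limit of hyperbolic maps, by the argument of Bassanelli and Berteloot (see [BG, Introduction]).

**Part 2, when $J\ne\widehat{\mathbb C}$.** By Theorem A, the connecting lemma of [RL] applies to $f$. We use it in the following form [RL, Theorems C and D, Lemma 8.4(3)].

> Let $\delta$ be small. For each $v\in f(\mathrm{Crit}')$, let $w_v\in B(v,\delta)$ have an orbit avoiding $\widetilde B(2\delta)$. Then there are a rational map $Q$ of degree $d$, tending to $f$ as $\delta\to0$, and a homeomorphism $\chi$ conjugating $f$ to $Q$ outside $\widetilde B(2\delta)$. The critical values of $Q$ are the images under $\chi$ of the $w_v$ and of the Fatou critical values of $f$. The map $\chi$ sends Fatou points whose orbits avoid $\widetilde B(2\delta)$ to Fatou points of $Q$.

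We show that the $w_v$ can be chosen in the Fatou set. By [RL, Propositions 6.6 and 7.1], there are $\theta\in(0,1)$, $a>0$ and nice sets $V_j$ with $\widetilde B(a\theta^j)\subset V_j\subset\widetilde B(2a\theta^j)$ that have the following property. For large $j$, each component of $V_j$ contains a positive-area set of points never entering $V_{j+1}$. Since $J$ has zero area [RL, Theorem B], some of these are Fatou points.

Take the largest $j$ with $a\theta^{j+1}\ge2\delta$. Since $v\in J$, some point of $B(v,\delta/2)$ eventually enters $V_j$. Its first landing domain maps onto a component of $V_j$, and lies in $B(v,\delta)$ by backward contraction. Pulling back one of the Fatou points above gives $w_v$.

Thus $f$ is a limit of maps $Q$ whose critical points all lie in the Fatou set. (If $\mathrm{Crit}'=\emptyset$, take $Q=f$.) Such a map is hyperbolic unless it has parabolic cycles.

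If $Q$ has parabolic cycles, it is geometrically finite. By Cui and Tan [CT, Theorems 1.3 and 1.4], it is a limit of subhyperbolic maps that are topologically conjugate to it on their Julia sets. These maps are locally injective on their Julia sets, so they have no critical points there. They are therefore hyperbolic. ∎

Because the constants in Theorems A and B are uniform, we also obtain a universal bound in the quadratic family.

**Corollary.** *There is an absolute constant $K$ with the following property. If $f(z)=z^2+c$ has $c\in J$ and $\liminf_n|Df^n(c)|>K$, then all cycles of $f$ in $\mathbb C$ are repelling and $f$ is at most finitely renormalizable. Hence, by Yoccoz's theorem, the Mandelbrot set is locally connected at $c$.*

*Proof.* The Julia set contains $\pm\beta$, where $\beta$ is a fixed point with $1/2\le|\beta|\le2$. So our normalization holds. For large $K$, Theorem A gives BC($A$). Theorem B and the hypothesis $c\in J$ then show that all finite cycles are repelling.

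Suppose that $J_n\ni0$ are the nested small Julia sets of infinitely many simple renormalizations. If they shrink to a point, put $\delta=\max_{z\in f(J_n)}\operatorname{dist}(z,c)$ for large $n$. The continuum $f(J_n)$ contains $c$, has diameter at least $\delta$, and is mapped by an iterate onto $J_n\subset\widetilde B(0,2\delta)$. This contradicts BC(2).

Otherwise $\bigcap J_n$ meets the boundary of a small neighbourhood $V_0$ of $0$, constructed as in the first step of Lemma 4. The orbit of such a point avoids $V_0$, so its $\omega$-limit set is hyperbolic by Theorem B. This set lies in the intersection of the orbits of the $J_n$. But Levin and Przytycki [LP, Theorem 1.1] proved that this intersection contains no hyperbolic set. ∎
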